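\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}

\newcommand{\K}{\mathcal{K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\gtp}{\operatorname{gtp}}
\newcommand{\gS}{\operatorname{gS}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\sea}{\mathfrak{C}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\br}{\bar{r}}
\newcommand{\bj}{\bar{\jmath}}

\title[Categoricity in AECs with amalgamation]{Shelah's categoricity conjecture in tame AECs with amalgamation}
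\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Working in ZFC, we remove the prime models from Vasey's categoricity transfer and lower its threshold to the Hanf number $H_1 := \beth_{(2^{\LS(\K)})^+}$.

\begin{athm}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in $\lambda > \LS(\K)$. If $\K$ is $\chi$-tame for some $\chi < \lambda$, or is categorical in unboundedly many cardinals, then $\K$ is categorical in every $\lambda' \ge \min(\lambda, H_1)$.
\end{athm}

The proof combines OpenAI's recent eventual categoricity theorem, which provides no bound, with a new downward transfer. The latter uses no tameness and answers a question of Baldwin.

\begin{athm}
An AEC with amalgamation that is categorical in a successor $\lambda \ge H_1$ is categorical in every cardinal of $[H_1, \lambda]$.
\end{athm}

We also derive $\LS(\K)$-tameness over saturated models from categoricity.
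\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shelah's categoricity conjecture for abstract elementary classes (AECs) has an eventual form and a form with a prescribed threshold. This paper is about the second.\footnote{For background on AECs, Galois types and saturation, see \cite{Bal09}. Types are Galois types of single elements. $\K$ is \emph{$\chi$-tame} if distinct types over any model differ over some submodel of size at most $\chi$.}

\begin{notation}
Let $h(\kappa) := \beth_{(2^\kappa)^+}$. Given an AEC $\K$, let $H_1 := h(\LS(\K))$ and $H_2 := h(H_1)$.
\end{notation}

\begin{conjecture}[N.4.3 in \cite{She09}]\label{conj}
If $\K$ is categorical in some $\lambda \ge H_1$, then it is categorical in all $\lambda' \ge H_1$.
\end{conjecture}

Our starting point is a theorem of Vasey.

\begin{fact}[3.8 in \cite{Vas18}]\label{source}
Suppose that $\K$ has amalgamation, is $H_2$-tame, and that $\K_{\ge H_2}$ has primes. Then categoricity in one $\lambda > H_2$ implies categoricity in every $\lambda' \ge H_2$.
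\end{fact}

Vasey later reached $H_1$ for $\LS(\K)$-tame classes with amalgamation, provided that the class has primes or $\lambda$ is a successor \cite{Vas17a}. Leung \cite{Leu22} replaced primes by shortness and amalgamation over sets. Assuming the weak generalized continuum hypothesis (WGCH), Conjecture \ref{conj} holds for all AECs with amalgamation \cite{SV24, Vas19}. In ZFC, a recent preprint of OpenAI settles the eventual form, with no bound on where the tail starts:

\begin{fact}[The qualitative form of the main theorem of \cite{OAIa}]\label{openai}
An AEC categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.
\end{fact}

A companion preprint \cite{OAIb} shows that, under CH, this tail need not reach down to $H_1$. So Conjecture \ref{conj} can fail.\footnote{This contradicts a transfer for arbitrary AECs announced by Esp\'indola; see the discussion in \cite{OAIb}. We do not use that announcement.} The example does not have amalgamation. We show that with amalgamation the tail always reaches $H_1$.

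\medskip
\textbf{Main Theorem \ref{main}.}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in $\lambda > \LS(\K)$. Assume that $\K$ is $\chi$-tame for some $\chi < \lambda$, or that $\K$ is categorical in unboundedly many cardinals. Then $\K$ is categorical in all $\lambda' \ge \min(\lambda, H_1)$.
\medskip

Existence of arbitrarily large models is automatic when $\lambda \ge H_1$. So Fact \ref{source} is strengthened in three ways: primes are not needed, the tameness cardinal may be any $\chi < \lambda$, and the threshold is $H_1$ whatever $\chi$ is.

Part of this is formal. Tameness makes the categoricity spectrum unbounded \cite{Vas17a}, so Fact \ref{openai} gives a tail, and the downward transfer of \cite{Vas17a} then reaches $h(\chi + \LS(\K))$. Without tameness, Shelah's downward transfer from a successor \cite{She99} reaches $H_2$, or $\beth_{H_1}$ after the refinements reported in \cite{Vas17a}. Baldwin \cite[Problem D.1(5)]{Bal09} asked whether it reaches $H_1$. To our knowledge this has remained open in ZFC, and answering it is the main new step.

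\medskip
\textbf{Theorem \ref{successor}.}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in a successor $\lambda > \LS(\K)$. Then $\K$ is categorical in every cardinal of $[\min(\lambda, H_1), \lambda]$.
\medskip

Here is the idea. A failure of unidimensionality in a cardinal $\nu$ is witnessed by a Vaughtian pair for a minimal type, and we want to move this pair up to the predecessor of $\lambda$. In \cite{Vas17a} this is done inside one good frame defined on an interval of cardinals, which is where tameness enters. We have only a separate forking notion in each cardinal, and a minimal type may stop being minimal in a larger cardinal. We therefore let the type change. At a successor step we arrange that \emph{all} nonalgebraic extensions of the old type are omitted. To get through limit cardinals, we choose in advance, using Ehrenfeucht--Mostowski models, a continuous chain of types that is minimal in every cardinal.

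The last section treats categoricity cardinals that need not be successors. Shelah \cite{She99} and Vasey \cite{Vas17b} showed that types over saturated models below a large categoricity cardinal are $\chi$-tame for some $\chi < H_1$. We obtain $\chi = \LS(\K)$ (Theorem \ref{weak-tame}), which was known under WGCH \cite{Vas19}. This gives:

\medskip
\textbf{Corollary \ref{endpoint}.}
An AEC $\K$ with amalgamation that is categorical in some $\lambda \ge h(\LS(\K)^+)$ is categorical in $H_1$.
\medskip

Fact \ref{openai} comes from an unrefereed preprint, and we use it as a black box. It enters only in Theorem \ref{main} and, through it, in Corollary \ref{equiv}. All other results are independent of it.

The statement one would like is Conjecture \ref{conj}, in ZFC, for every AEC with amalgamation. \emph{We do not prove this.} We cannot rule out a non-tame class whose categoricity spectrum is bounded and has a member $\ge H_1$. Corollary \ref{equiv} shows that this is the only remaining case, and that our tameness hypothesis is necessary for the conclusion.

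\section{Vaughtian triples without tameness}

In this section we assume:

\begin{hypothesis}\label{hyp}
$\K$ is an AEC with amalgamation, joint embedding and no maximal models. We put $\kappa := \LS(\K)$, and $\K$ is categorical in $\lambda > \kappa$. We work inside a monster model $\sea$.
\end{hypothesis}

For $\nu > \kappa$, let $\Sat_\nu$ be the class of saturated models of size $\nu$. Recall that an isomorphism between submodels of size $<\nu$ of two members of $\Sat_\nu$ extends to an isomorphism between them. In particular $\Sat_\nu$ has at most one member up to isomorphism. The following facts rest on work of Shelah, Villaveces, VanDieren and Vasey.

\begin{fact}[Sections 4 and 5 of \cite{Vas17b}]\label{sat}\
\begin{enumerate}
\item The model of size $\lambda$ is saturated.
\item For $\nu \in [\kappa, \lambda)$, $\K$ is $\nu$-superstable (so stable in $\nu$) and has $\nu$-symmetry.
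\item Let $\nu \in (\kappa, \lambda)$. The limit models of size $\nu$ are exactly the members of $\Sat_\nu$. The union of an increasing chain of $\nu$-saturated models is $\nu$-saturated. Every subset of size at most $\nu$ of a $\nu$-saturated model lies in a submodel that belongs to $\Sat_\nu$.
\end{enumerate}
\end{fact}

We use two consequences freely. First, the union of a chain of length $\nu^+$ in $\K_\nu$, each successor member universal over the previous one, is in $\Sat_{\nu^+}$. Second, if $\rho < \lambda$ is a limit cardinal and $M_\nu \in \Sat_\nu$ increase with $\nu \in [\nu_0, \rho)$, then their union is in $\Sat_\rho$.

Superstability and symmetry yield a forking notion in each cardinal. No relation between the notions in different cardinals is asserted.

\begin{fact}[Section 2 of \cite{Vas19}]\label{fork}
Let $\nu \in (\kappa, \lambda)$. There is a relation ``$p \in \gS(N)$ does not fork over $M$'', for $M \le N$ in $\Sat_\nu$, with the following properties. We write $a \ind_M N$ if $\gtp(a/N)$ does not fork over $M$.
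\begin{enumerate}
\item It is invariant, monotone and transitive.
\item Each $p \in \gS(M)$ has exactly one extension to $N$ that does not fork over $M$. This extension is nonalgebraic if $p$ is.
\item (Local character) Let $\delta < \nu^+$ be a limit ordinal and let $\seq{M_i : i \le \delta}$ be increasing continuous in $\Sat_\nu$, with $M_{i+1}$ universal over $M_i$. Then each $p \in \gS(M_\delta)$ does not fork over some $M_i$, $i < \delta$.
\item (Symmetry) If $a \in N$ and $c \ind_M N$, then there is $N' \ge M$ in $\Sat_\nu$ with $c \in N'$ and $a \ind_M N'$.
\end{enumerate}
\end{fact}

From (2), after applying an automorphism of $\sea$, we get \emph{extension}: for any $a$ and any $M \in \Sat_\nu$ there is $M' \in \Sat_\nu$ universal over $M$ with $a \ind_M M'$.

Until Fact \ref{em}, fix $\nu \in (\kappa, \lambda)$. The next lemma is Shelah's conjugation property \cite[III.1.21]{She09}, which we need for two types at once.

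\begin{lem}\label{conjugation}
Let $M \le N$ be in $\Sat_\nu$ and let $p, q \in \gS(N)$ not fork over $M$. Then $(M, p \rest M, q \rest M) \cong (N, p, q)$.
\end{lem}
\begin{proof}
Let $N'$ be $(\nu, \omega)$-limit over $N$, and let $p', q'$ be the nonforking extensions of $p, q$ to $N'$. It suffices to show $(M, p \rest M, q \rest M) \cong (N', p', q')$, as the same argument applies with $N$ in place of $M$.

By uniqueness of the saturated model, $M = \bigcup_{n < \omega} M_n$ with $M_n \in \Sat_\nu$ and $M_{n+1}$ universal over $M_n$. By local character and transitivity, $p'$ and $q'$ do not fork over some $M_n$. Both $M$ and $N'$ are $(\nu, \omega)$-limit over $M_n$, so they are isomorphic over $M_n$. By Fact \ref{fork}(2), such an isomorphism is as required.
\end{proof}

\begin{defin}
Let $M \in \Sat_\nu$. A nonalgebraic $p \in \gS(M)$ is \emph{minimal} if it has exactly one nonalgebraic extension to each $N \ge M$ in $\Sat_\nu$. A \emph{Vaughtian triple in $\nu$} is a triple $(M, N, p)$ such that $M < N$ are in $\Sat_\nu$, $p \in \gS(M)$ is minimal, and $N$ omits $p$.
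\end{defin}

The nonalgebraic extension of a minimal type is its nonforking extension, and it is again minimal. Note that minimality refers to extensions of size $\nu$ only.

\begin{lem}\label{min-exist}
If $M \in \Sat_\nu$ and $c \notin M$, then $\gtp(c/M')$ is minimal for some $M' \ge M$ in $\Sat_\nu$.
\end{lem}
\begin{proof}
Suppose not, and put $M_0 := M$. Given $M_n \in \Sat_\nu$ with $c \notin M_n$, the type $\gtp(c/M_n)$ is not minimal. So it has a nonalgebraic forking extension over some $N \in \Sat_\nu$. Passing to a nonforking extension of that type, we may take $N$ universal over $M_n$. Moving $N$ over $M_n$, we may assume that $c$ realizes it. Let $M_{n+1} := N$. Then $\gtp(c/\bigcup_n M_n)$ contradicts local character.
\end{proof}

The arguments for the next lemma are those of \cite{She99} and \cite{GV06}.

\begin{lem}\label{dichotomy}\
\begin{enumerate}
\item If there is a Vaughtian triple in $\nu$, then some model of size $\nu^+$ is not saturated.
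\item If there is none, then every $\nu$-saturated model of size $>\nu$ is $\nu^+$-saturated.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $(M, N, p)$ be a Vaughtian triple. We build a strictly increasing continuous chain $\seq{M_i : i < \nu^+}$ in $\Sat_\nu$ of models omitting $p$, with $M_0 = M$. Given $M_i$, let $p_i$ be the nonalgebraic extension of $p$ to $M_i$. By Lemma \ref{conjugation} there is $M_{i+1} > M_i$ in $\Sat_\nu$ omitting $p_i$. A realization of $p$ in $M_{i+1} \setminus M_i$ would realize $p_i$, so $M_{i+1}$ omits $p$. The union has size $\nu^+$ and omits $p$.

(2) Let $N$ be $\nu$-saturated with $\|N\| > \nu$. By Fact \ref{sat}(3), it suffices to take $M \le M'$ in $\Sat_\nu$ with $M \le N$ and to embed $M'$ into $N$ over $M$. By Lemma \ref{min-exist} and uniqueness of the saturated model, there is a minimal $p \in \gS(M)$. As there is no Vaughtian triple:
\begin{quote}
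$(*)$ If $M \le P < Q$ are in $\Sat_\nu$, then some element of $Q \setminus P$ realizes $p$.
\end{quote}
We build increasing continuous chains $\seq{M_i : i \le \nu}$ and $\seq{M_i' : i \le \nu}$ in $\Sat_\nu$, with $M_i \le N$, and increasing embeddings $f_i : M_i \to M_i'$. Start with $M$, $M'$ and the identity. At step $i$ we consider a realization $b \in M_i'$ of $p$, if there is one. Since there are $\nu$ steps, we can arrange that every realization of $p$ in every $M_j'$, $j < \nu$, is considered at some step.

If $b \in f_i[M_i]$, change nothing. Otherwise choose $M_{i+1} \in \Sat_\nu$ with $M_i < M_{i+1} \le N$. By $(*)$, some $a \in M_{i+1} \setminus M_i$ realizes $p$. Both $f_i(\gtp(a/M_i))$ and $\gtp(b/f_i[M_i])$ are nonalgebraic extensions of $p$, so they are equal. Hence $f_i$ extends to $f_{i+1} : M_{i+1} \to \sea$ with $f_{i+1}(a) = b$. Let $M_{i+1}' \in \Sat_\nu$ contain $M_i' \cup f_{i+1}[M_{i+1}]$.

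At the end, every realization of $p$ in $M_\nu'$ lies in $f_\nu[M_\nu]$. By $(*)$, $f_\nu$ is onto $M_\nu'$, and $f_\nu^{-1} \rest M'$ is the required embedding.
\end{proof}

We now raise the cardinality by one step. Enlarging the base to absorb realizations is the idea behind Shelah's reduced triples. What matters for us is that the conclusion mentions no forking or minimality in $\nu^+$.

\begin{lem}\label{step}
Let $(M, N, p)$ be a Vaughtian triple in $\nu$ and let $a \in N \setminus M$. There are $M^+ \le N^+$ in $\Sat_{\nu^+}$ such that $M \le M^+$, $N \le N^+$, $a \notin M^+$, and every realization of $p$ in $N^+$ lies in $M^+$.
\end{lem}
\begin{proof}
\emph{Claim.} Let $M' \ge M$ be in $\Sat_\nu$ with $a \ind_M M'$, and let $c$ realize $p$. Then there is $M'' \in \Sat_\nu$, universal over $M'$, with $c \in M''$ and $a \ind_M M''$.

If $c \in M'$, use extension and transitivity. Otherwise $c$ realizes the nonalgebraic extension $p'$ of $p$ to $M'$. By Lemma \ref{conjugation}, some isomorphism $M \cong M'$ sends $p$ to $p'$ and $\gtp(a/M)$ to $\gtp(a/M')$. It therefore extends to an automorphism $g$ of $\sea$ fixing $a$. The model $g[N]$ contains $M' \cup \{a\}$ and omits $p'$, so $c \notin g[N]$. By minimality, $c \ind_{M'} g[N]$. By symmetry, there is $M_c \ge M'$ in $\Sat_\nu$ with $c \in M_c$ and $a \ind_{M'} M_c$. Extension over $M_c$ and transitivity now prove the claim.

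Build increasing continuous chains $\seq{M_i : i < \nu^+}$ and $\seq{N_i : i < \nu^+}$ in $\Sat_\nu$, starting with $M$ and $N$, so that:
\begin{itemize}
\item $M_i \le N_i$ and $a \ind_M M_i$;
\item $M_{i+1}$ is universal over $M_i$, and $N_{i+1}$ is universal over $N_i$;
\item every realization of $p$ in some $N_j$ belongs to some $M_i$.
\end{itemize}
The claim and bookkeeping handle successor steps. At limit steps, $a \ind_M M_i$ follows from local character and transitivity. By Fact \ref{fork}(2), $a \notin M_i$ for all $i$. Let $M^+$ and $N^+$ be the unions.
\end{proof}

To pass limit cardinals we use Ehrenfeucht--Mostowski models.

\begin{fact}[Chapter 8 of \cite{Bal09}]\label{em}
There is a functor $E$ from nonempty linear orders to $\K$ with $\|E(I)\| = |I| + \kappa$, and with $E(I) \le E(J)$ whenever $I \subseteq J$. There are $\kappa$ terms such that every element of $E(I)$ is $\tau(\bar{\imath})$ for one of these terms $\tau$ and a finite increasing $\bar{\imath}$ from $I$. Order embeddings induce $\K$-embeddings by substitution.
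\end{fact}

\begin{lem}\label{ordinal}
If $\kappa \le \mu < \lambda$, then $E(\mu^+)$ is saturated. If also $\mu > \kappa$, then $E(\alpha) \in \Sat_\mu$ for some $\alpha < \mu^+$ of cofinality $\kappa^+$.
\end{lem}
\begin{proof}
Let $0 < \gamma < \mu^+$. Any type over $E(\gamma)$ is realized in the saturated model $E(\lambda)$. Shifting down the finitely many indices $\ge \gamma$ of a realization, we see that it is realized in $E(\gamma + \omega)$. This proves the first assertion. For the second, use Fact \ref{sat}(3) to choose strictly increasing $\gamma_i < \mu^+$ and $M_i \in \Sat_\mu$, for $i < \kappa^+$, with $E(\gamma_i) \le M_i \le E(\gamma_{i+1})$. Let $\alpha := \sup_i \gamma_i$.
\end{proof}

Let $L_\nu$ be the set of finite sequences of ordinals below $\nu$, ordered lexicographically (compare \cite[Chapter 9]{Bal09}). These orders increase with the cardinal $\nu$, continuously at limit cardinals. Every ordinal $\gamma < \nu^+$ embeds into $L_\nu$. Indeed, if $\gamma > 1$ then $\gamma = \sum_{i < \xi} \gamma_i$ with $\xi \le \nu$ and each $\gamma_i < \gamma$, and by induction $\gamma_i$ embeds into the sequences that start with $i$.

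\begin{lem}\label{chain}
Let $\kappa < \nu_0 \le \mu < \lambda$, let $M \in \Sat_{\nu_0}$, and let $p \in \gS(M)$ be minimal. There are $M_\nu \in \Sat_\nu$ and minimal $p_\nu \in \gS(M_\nu)$, for cardinals $\nu \in [\nu_0, \mu]$, such that:
\begin{enumerate}
\item the models and the types increase with $\nu$;
\item $M_\rho = \bigcup_{\nu < \rho} M_\nu$ for every limit cardinal $\rho \in (\nu_0, \mu]$;
\item $(M_{\nu_0}, p_{\nu_0}) \cong (M, p)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first ignore (2). Let $c$ realize $p$. We choose increasing $W_\nu \in \Sat_\nu$ with $W_{\nu_0} = M$ and $\gtp(c/W_\nu)$ minimal. At stage $\nu > \nu_0$, there is a member of $\Sat_\nu$ that contains the earlier models but not $c$. If $\nu$ is a limit cardinal, take their union. If $\nu = \theta^+$, apply extension in $\theta$ along a chain of length $\nu$ starting at $W_\theta$. In both cases Lemma \ref{min-exist} then gives $W_\nu$.

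By Lemma \ref{ordinal} and saturation of $E(\lambda)$, we may assume that $W_\mu = E(\alpha)$ for a limit ordinal $\alpha < \mu^+$, and that $c = \tau(\br, \bj) \in E(\lambda)$ with $\br \subseteq \alpha$ and $\bj \subseteq \lambda \setminus \alpha$. The finite set $\br$ divides the rest of $\alpha$ into finitely many intervals, and the last one is infinite. For $\nu \in [\nu_0, \lambda]$, let $I_\nu$ be the order obtained from $\alpha$ by replacing each infinite one of these intervals with a copy of $L_\nu$. The $I_\nu$ form an increasing continuous chain, and $|I_\nu| = \nu$. Let $c'$ be the element $\tau(\br, \bj)$ of $E(I_\lambda + \bj)$, which we regard as a submodel of $\sea$.

We have $c' \notin E(I_\lambda)$. For suppose $c' = \sigma(\bar{\imath})$ with $\bar{\imath} \subseteq I_\lambda$. Each interval that we replaced is infinite. So there is an order embedding of $\bar{\imath} \cup \br \cup \bj$ into $\lambda$ that fixes $\br$ and $\bj$ and sends $\bar{\imath}$ into $\alpha$. This gives $c \in E(\alpha)$, a contradiction.

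Now let $\nu \in [\nu_0, \mu]$. Choose $X \subseteq \alpha$ of size $\nu$ with $\br \subseteq X$ and $W_\nu \le E(X)$. The trace of $X$ on each interval is a well-order of size at most $\nu$. So $X \cup \bj$ embeds into $I_\nu + \bj$ by a map that fixes $\br$ and $\bj$. The induced $\K$-embedding sends $c$ to $c'$, and $W_\nu$ onto some $W_\nu' \le E(I_\nu)$. Thus
\[
(W_\nu', \gtp(c'/W_\nu')) \cong (W_\nu, \gtp(c/W_\nu)),
\]
and in particular $\gtp(c'/W_\nu')$ is minimal.

The model $E(I_\lambda)$ has size $\lambda$, so it is saturated. We can therefore choose increasing $M_\nu \in \Sat_\nu$ with $E(I_\nu) \le M_\nu \le E(I_\lambda)$. At $\nu_0$ and at successor cardinals use Fact \ref{sat}(3). At a limit cardinal $\rho$ take the union, which contains $E(I_\rho)$ because the $I_\nu$ are continuous. Let $p_\nu := \gtp(c'/M_\nu)$. This is a nonalgebraic extension of the minimal type $\gtp(c'/W_\nu')$ to a saturated model of the same size, so it is minimal. Finally, (3) follows from Lemma \ref{conjugation}.
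\end{proof}

We can now prove the two main results of this section.

\begin{thm}\label{lift}
If there is a Vaughtian triple in some $\nu_0 \in (\kappa, \lambda)$, then there is one in every $\mu \in [\nu_0, \lambda)$.
\end{thm}
\begin{proof}
Let $(M, N, p)$ be a Vaughtian triple in $\nu_0$, fix $a \in N \setminus M$, and take $M_\nu, p_\nu$ from Lemma \ref{chain}. By induction on $\nu \in [\nu_0, \mu]$ we choose increasing models $P_\nu \le N_\nu$ in $\Sat_\nu$ and increasing isomorphisms $f_\nu : M_\nu \cong P_\nu$, such that $a \in N_\nu \setminus P_\nu$ and $N_\nu$ omits $f_\nu(p_\nu)$. Each $(P_\nu, N_\nu, f_\nu(p_\nu))$ is then a Vaughtian triple.

For $\nu_0$ take $M$, $N$ and the isomorphism given by Lemma \ref{chain}(3).

For $\nu^+$, apply Lemma \ref{step} to the triple in $\nu$ to get $P_{\nu^+} \le N_{\nu^+}$. By saturation, $f_\nu$ extends to $f_{\nu^+} : M_{\nu^+} \cong P_{\nu^+}$. A realization of $f_{\nu^+}(p_{\nu^+})$ in $N_{\nu^+}$ would realize $f_\nu(p_\nu)$ and hence lie in $P_{\nu^+}$. This is impossible, since $p_{\nu^+}$ is nonalgebraic.

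At a limit cardinal $\rho$ take unions. By Lemma \ref{chain}(2), $f_\rho$ has domain $M_\rho$. Each element of $N_\rho$ lies in an earlier $N_\nu$, so it does not realize the restriction $f_\nu(p_\nu)$ of $f_\rho(p_\rho)$.
\end{proof}

\begin{thm}\label{saturated}
If $\lambda$ is a successor, then every $\kappa^+$-saturated model whose size is in $(\kappa, \lambda]$ is saturated.
\end{thm}
\begin{proof}
Write $\lambda = \mu^+$. A Vaughtian triple in any $\nu \in (\kappa, \mu]$ would give one in $\mu$, by Theorem \ref{lift}. By Lemma \ref{dichotomy}(1) there would be a nonsaturated model of size $\lambda$, contradicting Fact \ref{sat}(1). So there are no such triples. If $N$ is $\kappa^+$-saturated and $\|N\| \le \lambda$, then Lemma \ref{dichotomy}(2) shows by induction on $\nu \in [\kappa^+, \|N\|]$ that $N$ is $\nu$-saturated.
\end{proof}

\section{Categoricity transfers in AECs with amalgamation}

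We no longer assume Hypothesis \ref{hyp}, but we keep writing $\kappa$ for $\LS(\K)$. We first recall how to reduce to that hypothesis.

\begin{fact}[Morley's method; see \cite{Bal09}]\label{hanf}
An AEC with L\"owenheim--Skolem number at most $\kappa$ whose models have sizes unbounded in $h(\kappa)$ has arbitrarily large models.
\end{fact}

\begin{lem}\label{reduce}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in $\lambda > \kappa$. Let $\K^*$ consist of the models of size at least $\kappa$ that can be jointly embedded with the model of size $\lambda$. Then $\LS(\K^*) = \kappa$ and $\K^*$ satisfies Hypothesis \ref{hyp}. Moreover, there is $\chi_0 \in (\kappa, H_1)$ such that every model of $\K$ of size at least $\min(\lambda, \chi_0)$ is in $\K^*$ and is $\kappa^+$-saturated.
\end{lem}
\begin{proof}
By amalgamation, joint embeddability is an equivalence relation, and each class is closed under submodels and extensions. So $\K^*$ is an AEC with amalgamation and joint embedding. It contains every model of size $\ge \lambda$, hence it has no maximal models.

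Consider the following AECs. The first consists of the models that cannot be jointly embedded with the model of size $\lambda$. In addition, for each $M \in \K^*_\kappa$ and $p \in \gS(M)$, take the class of extensions of $M$ that omit $p$, with constants for the elements of $M$. Each of these has L\"owenheim--Skolem number at most $\kappa$. By Fact \ref{sat}(1), none has a model of size $\ge \lambda$. By Fact \ref{hanf}, each has its sizes bounded below $H_1$. Up to isomorphism there are at most $2^\kappa$ of these classes, and $H_1$ has cofinality $(2^\kappa)^+$. So one $\chi_0 < H_1$ is a strict bound for all of them.
\end{proof}

\begin{thm}\label{successor}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in a successor $\lambda > \LS(\K)$. Then for some $\chi_0 < H_1$, $\K$ is categorical in every cardinal of $[\min(\lambda, \chi_0), \lambda]$.
\end{thm}
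\begin{proof}
Take $\K^*$ and $\chi_0$ from Lemma \ref{reduce}. By Theorem \ref{saturated}, every model whose size is in this interval is a saturated model of $\K^*$, and these are unique.
\end{proof}

To go upward we need Shelah's omitting type theorem \cite{She99}, in the form given in \cite[Section 9]{Vas17a}.

\begin{fact}\label{omit}
Let $\K$ be an AEC with amalgamation and let $\chi \ge \LS(\K)$. Let $M \le N$ with $\|M\| \ge \chi$ and $\|N\| \ge \beth_{(2^\chi)^+}(\|M\|)$, and let $p \in \gS(M)$. Suppose that for each $a \in N$ there is $M_0 \le M$ of size $\chi$ with $\gtp(a/M_0; N) \ne p \rest M_0$. Then in every cardinal $>\chi$ there is a model that is not $\chi^+$-saturated.
\end{fact}

Note that if $\delta$ is a nonzero multiple of $(2^\chi)^+$, then $\beth_{(2^\chi)^+}(\nu) \le \beth_\delta$ for all $\nu < \beth_\delta$.

\begin{thm}\label{main}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, categorical in $\lambda > \LS(\K)$. Assume one of the following:
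\begin{enumerate}
\item[(a)] $\K$ is $\chi$-tame for some $\chi < \lambda$.
\item[(b)] $\K$ is categorical in unboundedly many cardinals.
\end{enumerate}
Then for some $\chi_0 < H_1$, $\K$ is categorical in all $\lambda' \ge \min(\lambda, \chi_0)$.
\end{thm}
\begin{proof}
Take $\K^*$ and $\chi_0$ from Lemma \ref{reduce}.

We first recall from \cite[Section 9]{Vas17a} why (a) implies (b). We may assume $\chi \ge \kappa$. Let $\delta$ be a multiple of $(2^\chi)^+$ with $\beth_\delta > \lambda$, and let $N$ have size $\beth_\delta$. Suppose that $N$ omits a type $p$ over a smaller submodel $M$. Extending $M$ and $p$, we may assume $\|M\| \ge \chi$. By tameness, Fact \ref{omit} applies. It gives a nonsaturated model of size $\lambda$, contradicting Fact \ref{sat}(1). So all models of size $\beth_\delta$ are saturated models of $\K^*$, and $\K$ is categorical in $\beth_\delta$.

Now assume (b), and let $\lambda' \ge \min(\lambda, \chi_0)$. By Fact \ref{openai}, $\K$ is categorical in some successor $\lambda^* > \lambda + \lambda'$. Every model of size $\lambda'$ is a $\kappa^+$-saturated model of $\K^*$. By Theorem \ref{saturated}, applied with $\lambda^*$, it is saturated. Hence $\K$ is categorical in $\lambda'$.
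\end{proof}

\begin{remark}
Under (b), the theorem applies to the least categoricity cardinal above $\LS(\K)$. So the categoricity cardinals above $\LS(\K)$ form an end segment that starts below $H_1$. Under CH, amalgamation cannot be dropped from case (b), by \cite{OAIb}. Some hypothesis such as (a) or (b) is needed when $\lambda$ is a finite successor of $\LS(\K)$, by the Hart--Shelah example (see \cite{Bal09}).
\end{remark}

\section{Tameness from categoricity}

In this section the categoricity cardinal need not be a successor, and no tameness is assumed. Like Shelah's proof of weak tameness \cite{She99}, the next proof stretches an embedding by Morley's method. The new ingredient is the choice of the embedding: it sends realizations of two different types into a single indiscernible sequence. The idea of comparing an element with a parallel copy was suggested by the commutator argument of \cite{BHHKK}.

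\begin{thm}\label{weak-tame}
Assume Hypothesis \ref{hyp} and $\lambda \ge h(\kappa^+)$. Let $M$ be saturated with $\kappa < \|M\| < \lambda$. If $p, q \in \gS(M)$ agree on all submodels of $M$ of size $\kappa$, then $p = q$.
\end{thm}
\begin{proof}
By Lemma \ref{ordinal} we may assume that $M = E(\alpha)$, where $\alpha < \lambda$ has cofinality $\kappa^+$. Let $\sigma(\br, \bj)$ and $\tau(\br, \bj)$ realize $p$ and $q$ in $E(\lambda)$, where $\br = (r_1, \dots, r_m) \subseteq \alpha$ and $\bj \subseteq \lambda \setminus \alpha$. Adding dummy variables, we take both tuples nonempty.

Let $Z := \sum_{\beta < \kappa^+} \bj_\beta$ be an ordered sum of copies of $\bj$. For a linear order $J$, let
\[
I(J) := J + r_1 + J + \dots + r_m + J, \qquad S(J) := I(J) + Z.
\]
In $E(S(\emptyset)) = E(\br + Z)$, put
\[
a_\beta := \sigma(\br, \bj_\beta), \qquad b_\beta := \tau(\br, \bj_\beta), \qquad P_\beta := E\Bigl(\br + \sum_{\gamma < \beta} \bj_\gamma\Bigr).
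\]
Every well-order of size at most $\kappa$ embeds into $\alpha$ above $\br$. So the assumption on $p$ and $q$ gives
\begin{equation}\label{agree}
\gtp(a_\beta/P_\beta) = \gtp(b_\beta/P_\beta) \quad \text{for all } \beta < \kappa^+.
\end{equation}
Also, $\alpha$ embeds into $I(\alpha)$ over $\br$. Along this embedding, the types of any $a_\beta$ and any $b_{\beta'}$ over $E(I(\alpha))$ pull back to $p$ and $q$. It therefore suffices to find $\beta, \beta'$ such that $a_\beta$ and $b_{\beta'}$ have the same type over $E(I(\alpha))$.

\emph{Step 1: mixing the two sequences.}
We build increasing continuous embeddings $g_\beta : P_\beta \to E(\gamma_\beta)$, where $\seq{\gamma_\beta : \beta < \kappa^+}$ is strictly increasing and continuous in $\kappa^+$. Recall from Lemma \ref{ordinal} that $E(\kappa^+)$ is saturated. Start with any $g_0$.

Given $g_\beta$, choose $d_\beta \in E(\kappa^+)$ realizing the image under $g_\beta$ of the type in \eqref{agree}. Write $d_\beta = \rho_\beta(\bar{s}_\beta, \bar{t}_\beta)$, where $\rho_\beta$ is a term, $\bar{s}_\beta \subseteq \gamma_\beta$ and $\bar{t}_\beta \subseteq \kappa^+ \setminus \gamma_\beta$. Call $(\rho_\beta, \bar{s}_\beta)$ the \emph{code} of $\beta$. Let $x_\beta := a_\beta$ if the set of earlier ordinals with the same code has even order type, and $x_\beta := b_\beta$ otherwise. In either case, by \eqref{agree} and saturation, $g_\beta$ extends to $g_{\beta+1} : P_{\beta+1} \to E(\kappa^+)$ with $g_{\beta+1}(x_\beta) = d_\beta$. Choose $\gamma_{\beta+1}$ large enough.

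Let $g := \bigcup_\beta g_\beta$. At a limit $\beta$, the finite tuple $\bar{s}_\beta$ lies in some $\gamma_{\beta'}$ with $\beta' < \beta$. By Fodor's lemma, some code $(\rho, \bar{s})$ occurs for unboundedly many $\beta$. Among these $\beta$, each of $x_\beta = a_\beta$ and $x_\beta = b_\beta$ occurs unboundedly often.

\emph{Step 2: stretching.}
We claim that there are a linear order $T \supseteq \kappa^+$, a subset $U \subseteq T$, and a $\K$-embedding $G^* : E(S(\alpha)) \to E(T)$ extending $g$, such that:
\begin{enumerate}
\item[(i)] $G^*[E(I(\alpha))] \subseteq E(U)$;
\item[(ii)] the elements of $U$ occupy at most $\kappa$ different positions relative to $\kappa^+$.
\end{enumerate}

Let $H$ be the ordinal $h(\kappa^+)$. As $E(\lambda)$ is saturated and $H \le \lambda$, $g$ extends to a $\K$-embedding $G : E(S(H)) \to E(\lambda)$. For finite $w \subseteq H$, choose sets $U_w \subseteq T_w \subseteq \lambda$, increasing with $w$, such that $\kappa^+ \subseteq T_w$ and
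\[
G[E(S(w))] \subseteq E(T_w), \qquad G[E(I(w))] \subseteq E(U_w).
\]
We can take $|T_w| = \kappa^+$ and $|U_w| \le \kappa$. Fix enumerations $T_w = \{t_\xi(w) : \xi < \kappa^+\}$ and $U_w = \{u_\xi(w) : \xi < \kappa\}$.

Name the elements of $w$ by their positions in $w$, and color $w$ by the following data:
\begin{itemize}
\item the order and equality relations among the ordinals below $\kappa^+$ and all the $t_\xi(v)$ and $u_\xi(v)$, for $v \subseteq w$;
\item for each $v \subseteq w$, all equations expressing the $G$-image of a term on $S(v)$ as a term in the $t_\xi(v)$.
\end{itemize}
There are at most $2^{\kappa^+}$ colors, and $H = \beth_{(2^{\kappa^+})^+}$. So the Erd\H{o}s--Rado argument in Morley's omitting types theorem gives colors $\seq{c_n : n < \omega}$ with the following property: for each $n$ there is an $n$-element subset of $H$ all of whose $k$-element subsets have color $c_k$, for every $k \le n$.

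Use $c_{|w|}$ as a template to attach $T_w$, $U_w$ and a map $G_w : E(S(w)) \to E(T_w)$ to each finite $w \subseteq \alpha$. These data form a directed system, because every finite part of it is a copy of one that occurs in $H$. For the same reason each $G_w$ is a $\K$-embedding extending $g$. Let $T$, $U$ and $G^*$ be the direct limits. Then (i) holds. The position of $u_\xi(w)$ relative to $\kappa^+$ depends only on $\xi < \kappa$ and $|w|$, which gives (ii).

\emph{Step 3: conclusion.}
By (ii), there is $\beta_0 < \kappa^+$ such that each element of $U$ is either below $\gamma_{\beta_0}$ or above all of $\kappa^+$. Choose $\beta, \beta' \ge \beta_0$ with code $(\rho, \bar{s})$ such that $x_\beta = a_\beta$ and $x_{\beta'} = b_{\beta'}$. The map that fixes $U \cup \bar{s}$ and sends $\bar{t}_\beta$ to $\bar{t}_{\beta'}$ preserves the order. So $d_\beta$ and $d_{\beta'}$ have the same type over $E(U)$. These elements are $G^*(a_\beta)$ and $G^*(b_{\beta'})$. By (i), $a_\beta$ and $b_{\beta'}$ have the same type over $E(I(\alpha))$, as required.
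\end{proof}

\begin{cor}\label{endpoint}
Let $\K$ be an AEC with amalgamation, categorical in $\lambda \ge h(\LS(\K)^+)$. Then $\K$ is categorical in $H_1$. More generally, it is categorical in $\beth_\delta$ whenever $\delta$ is a nonzero multiple of $(2^{\LS(\K)})^+$ and $\beth_\delta \le \lambda$.
\end{cor}
\begin{proof}
By Fact \ref{hanf} and Lemma \ref{reduce}, we may assume Hypothesis \ref{hyp}, and every model $N$ of size $\beth_\delta$ is $\kappa^+$-saturated. Suppose that $N$ is $\nu$-saturated but not $\nu^+$-saturated, for some $\nu \in (\kappa, \beth_\delta)$. By Fact \ref{sat}(3), $N$ omits a type over some $M \le N$ in $\Sat_\nu$. By Theorem \ref{weak-tame}, Fact \ref{omit} applies with $\chi = \kappa$. This gives a nonsaturated model of size $\lambda$, a contradiction. So every model of size $\beth_\delta$ is saturated.
\end{proof}

The class in \cite{OAIb} is categorical in $h(\aleph_1)$ but not in $h(\aleph_0)$. Corollary \ref{endpoint} shows that even these two properties are incompatible with amalgamation.

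Finally, we show that the tameness hypothesis of Theorem \ref{main} is necessary.

\begin{cor}\label{equiv}
Let $\K$ be an AEC with amalgamation, categorical in some $\lambda \ge H_1$. The following are equivalent:
\begin{enumerate}
\item $\K$ is categorical in all $\lambda' \ge H_1$.
\item $\K$ is categorical in unboundedly many cardinals.
\item $\K$ is $\chi$-tame for some $\chi < \lambda$.
\item There is $\chi_0 < H_1$ such that distinct types over any model of size at least $\chi_0$ differ over a submodel of size $\LS(\K)$.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (1) implies (2) and (4) implies (3). By Fact \ref{hanf} and Theorem \ref{main}, (3) implies (1). Assume (2), and take $\K^*$ and $\chi_0$ from Lemma \ref{reduce}. By the proof of Theorem \ref{main}, every $M$ of size at least $\chi_0$ is a saturated model of $\K^*$. Apply Theorem \ref{weak-tame} with a categoricity cardinal above $\|M\| + h(\kappa^+)$ to get (4).
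\end{proof}

Thus, for AECs with amalgamation, Conjecture \ref{conj} is equivalent to the assertion that categoricity in some $\lambda \ge H_1$ implies $\chi$-tameness for some $\chi < H_1$. This is a form of a conjecture of Grossberg and VanDieren \cite[1.5]{GV06}. We leave it open in ZFC.

\end{document}
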